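\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cl}[1]{\mathsf{#1}}
\newcommand{\MA}{\cl{MA}}
\newcommand{\NP}{\cl{NP}}
\newcommand{\coRP}{\cl{coRP}}
\newcommand{\SIZE}{\cl{SIZE}}
\newcommand{\Ppoly}{\cl{P}/\mathrm{poly}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\Cert}{\textnormal{\textsc{Cert}}}
\newcommand{\Sum}{\textnormal{\textsc{Sum}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jet}{Jet}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Syn}{Syn}

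\title{Fixed-Polynomial Circuit Lower Bounds for $\MA$ without Advice\\ via Exact Certification of Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Santhanam (STOC '07, SICOMP '09) proved that Merlin--Arthur protocols with one bit of advice do not have circuits of size $n^k$, for any fixed $k$. The advice marks the input lengths on which the protocol keeps its promise. Aaronson and Wigderson suggested that it might be removable, and Chen, Hu, and Ren recently asked whether algebrization is a barrier to removing it.

In this work, we remove the advice. Our main tool is a proof system for circuit tautologies whose verifier accepts \emph{every} purported proof with probability either $1$ or at most $1/2$, so that there is no promise to violate. We obtain the following results.
\begin{enumerate}
\item For every $k$, $\MA\not\subseteq\SIZE[O(n^k)]$. The hard languages even lie in $\exists\cdot\coRP$. Moreover, $\cl{MATIME}[T]\not\subseteq\Ppoly$ for every time-constructible $T(n)=n^{\omega(1)}$.
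\item If $\cl{P}=\cl{BPP}$, or merely $\cl{P}=\cl{RP}$, then $\NP\not\subseteq\SIZE[O(n^k)]$ for every $k$, and $\cl{NEXP}\not\subseteq\Ppoly$. Earlier results of this kind either derandomize promise problems or allow an arithmetic lower bound as an alternative conclusion.
\item For some $\eta>0$, unsatisfiability of general $\ell$-input circuits $C$ has a Merlin--Arthur protocol running in time $2^{(1-\eta)\ell}\poly(|C|)$.
\end{enumerate}
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

A first step toward $\NP\not\subseteq\Ppoly$ would be to show that $\NP$ does not have circuits of size $n^k$ for any fixed $k$. This is open even for $k=1$. Such fixed-polynomial lower bounds are known for larger classes, including $\Sigma_2\cl{P}$~\cite{Kan82}, $\cl{S}_2\cl{P}$~\cite{Cai07}, and $\cl{PP}$~\cite{Vin05}. All three contain $\MA$, the version of $\NP$ in which the verifier may toss coins.

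\paragraph{One bit of advice.}
Buhrman, Fortnow, and Thierauf~\cite{BFT98} proved that the exponential-time analogue of $\MA$ is not in $\Ppoly$. Santhanam~\cite{San09} brought their method down to polynomial time and proved fixed-polynomial lower bounds for promise-$\MA$ and for $\MA/1$. In his protocol, Merlin sends a small circuit that is supposed to compute a hard function, and Arthur spot-checks it. If the best circuit of the permitted size is only approximately correct, Arthur may accept with an intermediate probability. The advice bit switches the protocol off on such input lengths.

\paragraph{Languages versus promise problems.}
The same difficulty separates two forms of derandomization. Derandomizing promise-$\cl{BPP}$ implies $\cl{NEXP}\not\subseteq\Ppoly$~\cite{IKW02}. From $\cl{P}=\cl{BPP}$, Kabanets and Impagliazzo~\cite{KI04} deduced that either $\cl{NEXP}\not\subseteq\Ppoly$ or the permanent is hard for arithmetic circuits. Whether the Boolean lower bound alone follows has remained open (see, e.g.,~\cite{DPV21}). Their argument uses the fact that a \emph{language} in $\coRP$ can check an arithmetic circuit for the permanent exactly. This suggests a question:
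\begin{quote}\centering
Can a $\coRP$ language certify that a Boolean circuit is correct on \emph{all} inputs?
\end{quote}

We construct a language $\Cert\in\coRP$ consisting of pairs (circuit, certificate), in which the circuit is always a tautology. Let $\calN$ be the class of languages that reduce to $\Cert$ by nondeterministic polynomial-time many-one reductions, so that $\calN\subseteq\exists\cdot\coRP\subseteq\MA$. We show that if $\calN$ has fixed-polynomial size circuits, then \emph{every} tautology has a certificate of polynomial length. This contradicts Kannan's theorem.

\subsection{Circuit Lower Bounds for \texorpdfstring{$\MA$}{MA}}

\begin{theorem}\label{thm:main}
For every $k\ge1$, $\calN\not\subseteq\SIZE[O(n^k)]$. In particular,
\[\MA\not\subseteq\SIZE[O(n^k)].\]
\end{theorem}

Aaronson and Wigderson~\cite{AW09} raised the possibility of proving this bound by arithmetization. Chen, Hu, and Ren~\cite{CHR25} noted the lack of progress and asked whether an algebrization barrier explains it. Theorem~\ref{thm:main} proves the lower bound itself. Since all our hard languages reduce to one problem, we also get a single language that is hard for all polynomial sizes.

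\begin{corollary}\label{cor:superpoly}
For every time-constructible $T(n)=n^{\omega(1)}$, $\cl{MATIME}[T]\not\subseteq\Ppoly$.
\end{corollary}

For comparison, the advice-free win-win argument of~\cite{BFT98,MVW99} needs half-exponential time to reach this conclusion.

\subsection{Circuit Lower Bounds from Derandomizing Languages}

The only randomized step in our protocols is a test for membership in $\Cert$. Derandomizing this one language therefore gives Boolean circuit lower bounds.

\begin{corollary}\label{cor:derand}
If $\coRP\subseteq\NP$, then $\NP\not\subseteq\SIZE[O(n^k)]$ for every $k$. If $\coRP\subseteq\bigcap_{\eps>0}\cl{NTIME}[2^{n^\eps}]$, then $\cl{NEXP}\not\subseteq\Ppoly$. In particular, both conclusions follow from $\cl{P}=\cl{BPP}$.
\end{corollary}

\subsection{Merlin--Arthur Protocols for General Circuits}

Williams~\cite{Wil16} gave a Merlin--Arthur protocol running in time about $2^{\ell/2}$ for the unsatisfiability of $\ell$-input circuits of size $2^{o(\ell)}$ and depth $o(\ell)$. A single step of our proof system saves a constant fraction of the exponent with no restriction on depth.

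\begin{corollary}\label{cor:unsat}
There is an $\eta>0$ such that unsatisfiability of $\ell$-input circuits $C$ has a Merlin--Arthur protocol running in time $2^{(1-\eta)\ell}\poly(|C|)$ on a random-access machine.
\end{corollary}

\subsection{Technical Overview}

Suppose that Merlin proves that $C$ is a tautology by sending a small circuit $P$ whose truth table is a probabilistically checkable proof. To exclude intermediate acceptance probabilities, he could also prove that this truth table has no errors at all. That statement is another tautology, so we have made progress only if it is a smaller one. We measure size by \emph{volume}: the number of gates times the number of input assignments.

\paragraph{Halving the volume.}
The usual proofs contain an encoding of all gate values on all inputs, so they increase the volume. However, Arthur can compute any of these gate values himself. Merlin needs to supply only the \emph{redundant} part of the encoding. If this part is shorter than the volume by a factor well above $|P|$, then checking it exactly is a tautology of smaller volume. We thus need a code whose redundancy is a $1/\poly(|P|)$ fraction of its length, and which supports local tests and multiplication with $\poly(|P|)$ queries.

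\paragraph{A low-degree extension with small redundancy.}
Let $\partial=\sum_i a^{i-1}\partial/\partial x_i$ be the derivative in direction $v(a)=(1,a,\dots,a^{m-1})$. We pack $\mu$ arrays of data into one polynomial $A(x,a)$, so that $A,\partial A,\dots,\partial^{\mu-1}A$ display the data on the grid $\F_p^m$. On a line in direction $v(\alpha)$, the polynomial has degree less than $(\mu+m)p$. Hence $O(m)$ further derivatives at each grid point determine it on the whole line. These derivatives are the redundancy, and they are an $O(m^2/\mu)$ fraction of the data. All these lines lie on one irreducible surface, which gives a Schwartz--Zippel lemma for them. We can therefore test polynomial identities on a random line.

To make the test exact, Merlin also supplies a much shorter syndrome of the encoding and of the gate constraints. An error-locator argument shows that an encoding which passes most tests is close to a codeword. The syndrome then shows that it has no errors.

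\paragraph{Short certificates from small circuits.}
A certificate is a chain of such steps that ends in a circuit small enough for brute force. Assume that $\calN\subseteq\SIZE[O(n^k)]$. The honest proof at each step is computed from exponential sums. If sums over $\ell$ variables have small circuits, we obtain certificates for tautologies of volume $2^{4\ell}$. These certify sums over $\ell+1$ variables, which then have small circuits by our assumption, and the induction continues.

One obstacle remains: each circuit in the chain depends on the previous one, so their sizes could grow polynomially at every step. We use an easy witness lemma after each step to replace the chain by one with a short description. This keeps all sizes below one fixed polynomial.

\subsection{Related Works}

\paragraph{Circuit lower bounds.}
Near-maximum lower bounds are now known for $\cl{S}_2\cl{E}$~\cite{CHR24,Li24} and for $\cl{E}^{\mathrm{pr}\MA}/1$~\cite{RW26}. Recent accounts of fixed-polynomial lower bounds appear in~\cite{HV26,CGGM26}. The latter also proves that either $\cl{NE}$ needs near-maximum circuits or a constant-free form of Valiant's conjecture holds. Our easy witness lemma adapts the one of Murray and Williams~\cite{MW20}, which builds on~\cite{IKW02,San09}.

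\paragraph{Codes and proof systems.}
Using derivatives to obtain high rate is the idea behind multiplicity codes~\cite{KSY14}. We keep only the derivatives along a curve of directions, which makes the symbols short. Proofs in which the verifier has its own access to the data were studied in~\cite{GR18}, and high-rate encodings were used to shorten interactive oracle proofs in~\cite{RR20}. Polynomial identities are used to check a proof exactly in~\cite{KI04,Wil16,BBCGI19}. We also use error locators~\cite{WB86}, expander codes~\cite{SS96}, and a recursion on shrinking redundancy in the style of Spielman~\cite{Spi96}. For other locally testable codes that support multiplication, see~\cite{DLZ25,GJ26}.

\subsection{Open Problems}

Our lower bound holds infinitely often, and we do not obtain it for $\MA\cap\cl{coMA}$. It does not improve the half-exponential size bound for exponential-time $\MA$. The proof cannot relativize~\cite{BFT98}, and we have not worked out an algebrized version. Finally, we do not know whether $\Cert$ can be replaced by polynomial identity testing. That would remove the arithmetic alternative from the theorem of~\cite{KI04}.

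\section{Preliminaries}

Circuits have at least one input and use NAND gates of fan-in two. The size $|C|$ includes the input gates, and an oracle gate costs its fan-in. We write $\ell(C)$ for the number of inputs and
\[\vol(C)=|C|\cdot2^{\ell(C)}\]
for the \emph{volume}. A \emph{tautology} is a circuit that accepts every input. A circuit of size $n$ has a description of $O(n\log n)$ bits, which may be padded. The circuit complexity of a string is that of the function whose truth table is the string followed by $10\cdots0$, up to the next power of two. Logarithms are base $2$.

A language $L$ is in $\exists\cdot\coRP$ if there is a language $R\in\coRP$ such that $x\in L$ exactly when $(x,w)\in R$ for some $w$ of polynomial length. Clearly $\exists\cdot\coRP\subseteq\MA$. We use three known results.

\begin{theorem}[\cite{Kan82}]\label{thm:kannan}
For every $k$, $\Sigma_2\cl{P}\not\subseteq\SIZE[O(n^k)]$. Moreover, some language in $\cl{PSPACE}$ has circuit complexity greater than $n^{k+1}$ on every sufficiently large length $n$.
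\end{theorem}

\begin{theorem}[\cite{Uma03}]\label{thm:umans}
There are a constant $g$ and a deterministic polynomial-time algorithm with the following property. Given a circuit $D$ and a string of circuit complexity at least $s^g$, where $s\ge\max\{10,|D|\}$, it estimates the acceptance probability of $D$ to within $1/10$.
\end{theorem}

\begin{theorem}[\cite{TV07,San09}; see also \cite{MW20}]\label{thm:checker}
There is a $\cl{PSPACE}$-complete language $L^\star$ with the following properties.
\begin{enumerate}
\item $L^\star$ is decidable in polynomial time using queries to $L^\star$ on strictly shorter strings.
\item There is a probabilistic polynomial-time oracle machine, the \emph{checker}, whose queries have the same length as its input $y$. If $y\in L^\star$, it always accepts with oracle $L^\star$. If $y\notin L^\star$, it accepts with probability at most $1/3$ with every oracle.
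\end{enumerate}
\end{theorem}

\section{A Low-Degree Extension with Small Redundancy}\label{sec:code}

Fix a prime $p$ and an integer $m\ge1$. Let $\F=\F_p$, $\Gamma=\F^m$, and $v(a)=(1,a,\dots,a^{m-1})$. We work with polynomials $G\in\F[x_1,\dots,x_m,a]$, and $\deg_xG$ denotes the total degree in $x$. The \emph{weight} $\|G\|$ is the weighted degree in which $a$ has weight $1$ and each $x_i$ has weight $m/p$. A \emph{box polynomial} is a polynomial in $x$ of degree less than $p$ in each variable. Box polynomials correspond bijectively to functions $\Gamma\to\F$ and have weight at most $m^2$.

\subsection{A Schwartz--Zippel Lemma for Lines}

A \emph{flag} is a pair $(z,\alpha)\in\Gamma\times\F$. The \emph{trace} of $G$ at this flag is
\[G[z,\alpha]=G(z+tv(\alpha),\alpha)\in\F[t].\]
We combine all traces at $z$ into one power series. Let $u=t-t^p$ and
\[\xi_i=\sum_{e\ge0}(a^{i-1}u)^{p^e}\in\F[a][[t]]\qquad(1\le i\le m).\]
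Then $\xi_i-\xi_i^p=a^{i-1}u$ and $\xi_i\equiv a^{i-1}t\pmod{t^p}$. Substituting $a=\alpha\in\F$ makes the sum telescope to $\alpha^{i-1}t$. The \emph{branch} of $G$ at $z$ is $G_z=G(z+\xi,a)\in\F[a][[t]]$. It satisfies
\begin{equation}\label{eq:branch}
G_z|_{a=\alpha}=G[z,\alpha],\qquad G_z\equiv G(z+tv(a),a)\pmod{t^p}.
\end{equation}

\begin{lemma}\label{lem:sz}
Every branch of a nonzero box polynomial is nonzero. If a polynomial $G$ has zero trace on more than a $\|G\|/p$ fraction of the flags, then all its branches, and hence all its traces, are zero.
\end{lemma}

\begin{proof}
Let $k_0=\F(a,u)$ and $k_1=k_0(\xi_1,\dots,\xi_m)$, viewed as subfields of $\F(a)((t))$. The roots of $X-X^p-a^{i-1}u$ are the elements of $\xi_i+\F$. So $k_1/k_0$ is Galois, and its automorphisms act on $\xi$ as translations by a subgroup of $\Gamma$.

Suppose this subgroup is proper. Then some combination $h=\sum_i\beta_i\xi_i$ with $0\ne\beta\in\F^m$ is fixed by it, and so lies in $k_0$. Now $h-h^p=u\sum_i\beta_ia^{i-1}$ has degree $1$ in $u$. This is impossible, since for a rational function $h$ the degree of $h-h^p$ is either at most $0$ or a multiple of $p$.

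Thus the Galois group is $\Gamma$, and the branches of any $G$ are conjugate. In particular, they are all zero or all nonzero. The $p^m$ box monomials in $\xi$ span $k_1$ over $k_0$, so they form a basis. This proves the first statement.

For the second, suppose that all branches of $G$ are nonzero. The polynomial $\prod_{z\in\Gamma}G(x+z,a)$ is invariant under translations by $\Gamma$. Hence it equals $H(y,a)$ for a polynomial $H$, where $y_i=x_i-x_i^p$. Give each $y_i$ weight $m$. Distinct monomials of $H$ have distinct leading monomials in $(x,a)$, so $H$ has weighted degree at most $p^m\|G\|$. It follows that
\[\prod_{z\in\Gamma}G_z=H(u\,v(a),a)\]
is a nonzero polynomial in $(t,a)$ of degree at most $p^m\|G\|$ in $a$. If $G[z,\alpha]=0$, then $a-\alpha$ divides $G_z$. So at most $p^m\|G\|$ of the $p^{m+1}$ flags have zero trace.
\end{proof}

\subsection{Tables and Their Extensions}

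\begin{definition}
A \emph{table of order $M$} is a map $J:\Gamma\to\F[a,t]$ whose values have degree less than $M$ in $t$. Its \emph{width} is the largest degree in $a$ of a value. Its \emph{interpolant} $J\ip{z,\alpha}$ at a flag is the unique $f\in\F[t]$ of degree less than $Mp$ such that
\[f(\tau+t)\equiv J(z+\tau v(\alpha))|_{a=\alpha}\pmod{t^M}\qquad\text{for all }\tau\in\F.\]
The table is \emph{valid} if it has width at most $2Mm$ and all its interpolants have degree less than $(M-2m)p$.
\end{definition}

The interpolant exists by the Chinese remainder theorem. It depends linearly on the $p$ values of $J$ on a line.

A polynomial $G$ gives the table $\Jet_M(G):z\mapsto G(z+tv(a),a)\bmod t^M$, of width at most $\deg_aG+Mm$. If $\deg_xG<Mp$, the interpolants of this table are the traces of $G$.

In the other direction, let $J$ have order $M\le p$. Let $\widehat J_j(x,a)$ be the polynomial that has degree less than $p$ in each $x_i$ and agrees, at every $z\in\Gamma$, with the coefficient of $t^j$ in $J(z)$. With $\partial=\sum_i a^{i-1}\partial/\partial x_i$, define
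\begin{equation}\label{eq:ext}
\Ext_M(J)=\sum_{i+j<M}(x_1-x_1^p)^{i+j}\,\frac{(-\partial)^i\widehat J_j}{i!}.
\end{equation}
Note that applying $\partial$ to a polynomial differentiates each of its traces.

\begin{lemma}\label{lem:ext}
Let $m\le M\le p$, let $J$ have order $M$ and width at most $\Delta$, and let $G=\Ext_M(J)$.
\begin{enumerate}
\item $\Jet_M(G)=J$.
\item $\deg_xG<(M+m)p$, $\ \deg_aG\le\Delta+(M-1)(m-1)$, and $\|G\|\le\Delta+3Mm$.
\item If all interpolants of $J$ have degree less than $(M-m)p$, then $G[z,\alpha]=J\ip{z,\alpha}$ at every flag.
\end{enumerate}
\end{lemma}

\begin{proof}
Substitute $x=z+tv(a)$. Then $x_1-x_1^p$ becomes $t-t^p\equiv t\pmod{t^M}$, and $\partial^i\widehat J_j$ becomes the $i$-th derivative of $f(t)=\widehat J_j(z+tv(a),a)$. Taylor's formula gives
\[\sum_{i<M-j}(-t)^if^{(i)}(t)/i!\equiv f(0)\pmod{t^{M-j}},\]
which proves the first item. The second follows term by term from \eqref{eq:ext}.

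For the third, fix $\alpha$ and define
\[H(x)=\sum_{y\in\Gamma:\,y_1=0}J\ip{y,\alpha}(x_1)\prod_{i=2}^m\bigl(1-(x_i-\alpha^{i-1}x_1-y_i)^{p-1}\bigr).\]
Then $\deg H<Mp$, and $H(z+tv(\alpha))=J\ip{z,\alpha}$ for every $z$. Repeatedly replace $x_i^p$ by $x_i-\alpha^{i-1}X$, where $X$ is a new variable that we count as having degree $p$. This ends with $\sum_{j<M}X^jH_j(x)$ for box polynomials $H_j$. The relation $x_i-x_i^p=\alpha^{i-1}(x_1-x_1^p)$ holds on every line $z+tv(\alpha)$. So
\[H'=\sum_{j<M}(x_1-x_1^p)^jH_j\]
has the same restrictions to these lines as $H$.

By \eqref{eq:ext}, $G(x,\alpha)$ also has this form. Write $G(x,\alpha)-H'=\sum_{j<M}(x_1-x_1^p)^jE_j$ with box polynomials $E_j$. By the first item, this difference vanishes modulo $t^M$ on every line $z+tv(\alpha)$. If $j$ were the least index with $E_j\neq0$, then its $t^j$ coefficient $E_j(z)$ would be nonzero for some $z$. Hence $G(x,\alpha)=H'$.
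\end{proof}

\subsection{Syndromes}

We now define a short syndrome that detects sparse errors and commutes with translations. Let $Q\ge2m$ be a power of $p$, and let $K=Q^2$ and $d=2mQ$.

Following~\cite{AGHP92}, identify $b\in[K]$ with $(\beta,\beta')\in\F_Q^2$ and let $g_b=(\mathrm{Tr}(\beta'\beta^i))_{0\le i<m}\in\Gamma$. The average of a nontrivial character of $\Gamma$ over the $g_b$ is the probability that a fixed nonzero polynomial of degree less than $m$ vanishes at a random $\beta$. It therefore lies in $[0,m/Q]$.

Fix $K+d$ distinct points of $\F_{Q^3}$. Let $\sigma$ be the $\F$-linear map that interpolates a vector in $\F^K$ on the first $K$ points, evaluates the result on the other $d$ points, and writes these values in a basis over $\F$. A nonzero vector in $\ker\sigma$ has more than $d$ nonzero entries. The same holds for vectors with entries in any $\F$-vector space, as we see by applying a linear functional. Fast interpolation and multipoint evaluation~\cite[Chapter~10]{GG13} give a Boolean circuit for $\sigma$ of size $K(\log K)^{O(1)}$, constructible in time $\poly(K)$.

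For a list $f=(f_1,\dots,f_K)$ of functions from $\Gamma$ to an $\F$-vector space, define
\[\Syn(f)(z)=\Bigl(\sigma\bigl((f_b(z))_b\bigr),\ \sigma\bigl((f_b(z+g_b))_b\bigr)\Bigr).\]
This is a list of $\rho=12mQ\log_pQ$ functions. If the length of $f$ is a multiple of $K$, we apply $\Syn$ to each group of $K$ functions. The same formula, with $x$ in place of $z$, defines $\Syn$ on lists of polynomials. Every output is a linear combination of translates of the inputs. Hence $\Syn$ commutes with taking traces, branches, jets and interpolants.

\begin{lemma}\label{lem:syn}
If $\Syn(f)=0$ and $f(z)\ne0$ for at most a $1/K$ fraction of the points $z$, then $f=0$.
\end{lemma}

\begin{proof}
It suffices to treat one group. Suppose $f\ne0$. Let $Z_0$ be the set of $z$ with some $f_b(z)\neq0$, and $Z_1$ the set of $z$ with some $f_b(z+g_b)\ne0$. View each pair $(z,b)$ with $f_b(z)\ne0$ as an edge from $z\in Z_0$ to $z-g_b\in Z_1$. Each vertex of $Z_0$ and of $Z_1$ meets more than $d$ such edges. The expander mixing lemma gives
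\[2mQ\sqrt{|Z_0||Z_1|}<K|Z_0||Z_1|/p^m+mQ\sqrt{|Z_0||Z_1|}.\]
Since $|Z_1|\le K|Z_0|$, we get $|Z_0|/p^m>m/K\ge1/K$, a contradiction.
\end{proof}

\subsection{Decoding}

Let
\[\delta=\frac1{8Kp},\qquad \eps=\frac{\delta}{mp^2}.\]

\begin{lemma}\label{lem:decode}
Let $M\ge3m$ and $p\ge40Mm$. Let $U\subseteq\F[a,t]$ be a linear space of polynomials with $\deg_t<M$ and $\deg_a\le2Mm$. Let $J=(J_b)$ be a list of $U$-valued tables whose length is a multiple of $K$, and let $\Sigma$ be a list of valid $U$-valued tables, all of order $M$. Suppose that the following hold at all but an $\eps$ fraction of the flags $(z,\alpha)$:
\begin{enumerate}
\item[\textup{(T1)}] $\deg J_b\ip{z,\alpha}<(M-2m)p$ for every $b$;
\item[\textup{(T2)}] $\Syn(J)\ip{z,\alpha}=\Sigma\ip{z,\alpha}$.
\end{enumerate}
Then there is a list $J^*$ of valid $U$-valued tables such that $\Syn(J^*)=\Sigma$, and $J^*(z)=J(z)$ for all but a $\delta$ fraction of the points $z$.
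\end{lemma}

\begin{proof}
Call a flag \emph{bad} if (T1) or (T2) fails there. Let $\calL$ be the space of box polynomials whose trace is zero at every bad flag. Each flag imposes at most $mp$ linear conditions. So $\calL$ has codimension at most $\eps p^{m+1}\cdot mp=\delta p^m$ among the box polynomials.

\paragraph{Step 1: Decoding to rational functions.}
For $\Lambda\in\calL$, consider the table $z\mapsto\Lambda_zJ_b(z)\bmod t^M$, which has width at most $3Mm$. The product $\Lambda[z,\alpha]\,J_b\ip{z,\alpha}$ is zero at a bad flag and has degree less than $(M-m)p$ at any other flag. So it is the interpolant of this table. Let $G_{\Lambda,b}$ be the extension of the table. By Lemma~\ref{lem:ext} and \eqref{eq:branch}, it has weight at most $6Mm$, and
\begin{equation}\label{eq:num}
G_{\Lambda,b}[z,\alpha]=\Lambda[z,\alpha]\,J_b\ip{z,\alpha},\qquad (G_{\Lambda,b})_z\equiv\Lambda_zJ_b(z)\pmod{t^M}
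\end{equation}
for all $z$ and $\alpha$. For $\Lambda,\Lambda'\in\calL$, the polynomial $\Lambda'G_{\Lambda,b}-\Lambda G_{\Lambda',b}$ has weight less than $p$ and only zero traces. By Lemma~\ref{lem:sz}, the Laurent series
\[F_b(z)=(G_{\Lambda,b})_z/\Lambda_z\in\F(a)((t))\]
is therefore well defined and does not depend on the nonzero $\Lambda\in\calL$.

\paragraph{Step 2: Computing their syndrome.}
Write $\Lambda^g(x)=\Lambda(x-g)$. Since $(K+1)\delta<1$, there is a nonzero $\Lambda$ such that $\Lambda^g\in\calL$ for all $g\in\{0,g_1,\dots,g_K\}$. For such $g$, the series $\Lambda_zF_b(z+g)$ is the branch at $z$ of $G_{\Lambda^g,b}(x+g,a)$. The trace of that polynomial at $(z,\alpha)$ is $\Lambda[z,\alpha]\,J_b\ip{z+g,\alpha}$.

Taking linear combinations, $\Lambda_z\Syn(F)(z)$ is the branch at $z$ of a list of polynomials of weight at most $6Mm$, independent of $z$, with traces
\[\Lambda[z,\alpha]\,\Syn(J)\ip{z,\alpha}=\Lambda[z,\alpha]\,\Sigma\ip{z,\alpha}.\]
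This equality holds at every flag, because $\Lambda$ vanishes at the bad ones. As $\Sigma$ is valid, $\Lambda\cdot\Ext_M(\Sigma)$ has the same traces, and its weight is at most $6Mm$. Lemma~\ref{lem:sz} gives
\begin{equation}\label{eq:synF}
\Syn(F)(z)=(\Ext_M(\Sigma))_z\qquad\text{for all }z\in\Gamma.
\end{equation}

\paragraph{Step 3: Removing the poles.}
Let $\widehat U$ be the $\F$-space of series in $\F[a][[t]]$ whose reduction modulo $t^M$ lies in $U$. The right side of \eqref{eq:synF} has all its entries in $\widehat U$.

If some $\Lambda\in\calL$ has $\Lambda(z)\neq0$, then $\Lambda_z$ is a unit of $\F[a][[t]]$. In this case \eqref{eq:num} shows that $F_b(z)\in\widehat U$ and $F_b(z)\equiv J_b(z)\pmod{t^M}$ for every $b$. Evaluations at distinct points are independent functionals on box polynomials, so this case covers all but at most $\delta p^m$ points.

Apply Lemma~\ref{lem:syn} in the quotient space $\F(a)((t))/\widehat U$. It shows that $F_b(z)\in\widehat U$ for all $b$ and $z$. Set $J_b^*(z)=F_b(z)\bmod t^M$. Then $\Syn(J^*)=\Sigma$, and $J^*$ agrees with $J$ outside a $\delta$ fraction of the points.

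\paragraph{Step 4: Validity.}
Fix $\alpha$, and consider $z\mapsto J^*\ip{z,\alpha}$ modulo the polynomials of degree less than $(M-2m)p$. This list of functions has zero syndrome, because $\Sigma$ is valid. It is zero at $z$ unless $(z,\alpha)$ is bad or the line through $z$ contains a point where $J^*$ and $J$ differ. These exceptions form at most an $\eps p+\delta p\le1/K$ fraction of the points. By Lemma~\ref{lem:syn}, the list is zero everywhere.
\end{proof}

\section{Halving the Volume of a Tautology}

In this section we reduce one tautology to a smaller one. The parameter $S$ will bound the size of the circuit that represents Merlin's oracle.

\begin{theorem}\label{thm:step}
There is an absolute constant $c$ with the following property. Call a circuit $C$ and an integer $S$ \emph{admissible} if $S\ge\max\{c,\log\vol(C)\}$ and $2^{\ell(C)}>S^c$. From an admissible pair one can construct, in time $(S|C|)^c$, an oracle circuit $\Phi=\Phi_{C,S}$ and a randomized oracle algorithm $V=V_{C,S}$ running in time $(S|C|)^c$. Both query addresses of a single length, at most $c\log\vol(C)$. They satisfy:
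\begin{enumerate}
\item \textbf{Size:} $|\Phi|\le S^c$ and $\vol(\Phi)\le\vol(C)/(2S)$.
\item \textbf{Dichotomy:} Let $\pi$ be any oracle such that $\Phi^\pi$ is a tautology. Then either $V^\pi$ accepts with probability at most $1/2$, or $V^\pi$ always accepts and $C$ is a tautology.
\item \textbf{Completeness:} If $C$ is a tautology, there is an oracle $\pi_{C,S}$, equal to $1$ on at most $\vol(\Phi)$ addresses, for which $\Phi^{\pi_{C,S}}$ is a tautology and $V^{\pi_{C,S}}$ always accepts.
\item \textbf{Honest oracle:} Given $C$, $S$ and an address, the value of $\pi_{C,S}$ can be computed in time $(S|C|)^c$ with oracle access to
\[w\longmapsto\sum_{y\in\{0,1\}^{\ell(C)}}\gamma(C,S,w,y).\]
Here $\gamma$ is a fixed function to the nonnegative integers, computable in time $(S|C|)^c$. Both $w$ and the values of $\gamma$ have at most $c\log\vol(C)$ bits.
\end{enumerate}
\end{theorem}

\subsection{The Construction}

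\paragraph{Parameters.}
We choose constants $c_0$, $c_1$ and $c$, in this order. Let $\ell=\ell(C)$ and $\mu=S^{c_1}$. Let $p$ be the least prime that is at least $80\mu S$, and let $Q=p^{c_0}$ and $K=Q^2$. Let $m$ be the largest integer with $p^m\mu^2K\le2^\ell$, and let $M=\mu+3m$.

For large enough $c$, admissibility ensures that $1\le m\le S$, $\ 3m\le\mu$, and $\log K\le S$. Hence $p\ge40Mm$, and Section~\ref{sec:code} applies. Below, the exponents in $S^{O(1)}$ are absolute and do not depend on $c_1$.

\paragraph{Batching the inputs.}
Let $h=\lceil2^\ell/(\mu p^m)\rceil$, so that $\mu K\le h\le p\mu K$. Define a circuit $C^+$ whose input is the binary representation of the coordinates of $z\in\Gamma$ and of $\lambda\in\{0,\dots,\mu-1\}$. It computes the rank $I<\mu p^m$ of the pair $(z,\lambda)$, evaluates $C$ on $(Ih+i)\bmod2^\ell$ for all $0\le i<h$, and outputs the AND. Then $C$ is a tautology if and only if $C^+(z,\lambda)=1$ for all such $z$ and $\lambda$.

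Pad $C^+$ so that its size $W$ is a multiple of $\mu K$. We have $W\le h|C|S^{O(1)}$, and therefore
\begin{equation}\label{eq:W}
\mu p^mW\le\vol(C)\,S^{O(1)}.
\end{equation}
Index the gates by pairs $(b,j)$, where $1\le b\le B=W/\mu$ and $0\le j<\mu$. Let $T_b$ be the table of order $\mu$ and width less than $\mu$ defined as follows. The coefficient of $t^j$ in $T_b(z)$, evaluated at $a=\lambda$, is the value of gate $(b,j)$ in $C^+(z,\lambda)$. Each $T_b(z)$ can be computed in time $\poly(S,|C|)$.

\paragraph{Constraints.}
Introduce a variable $y_i$ for each gate $i$, and form a list $\varphi(x,a,y)$ of $2W$ polynomials.
\begin{itemize}
\item A NAND gate $i$ with children $i',i''$ contributes $y_i-1+y_{i'}y_{i''}$.
\item An input gate $i$ contributes $y_i-\psi$, where $\psi$ interpolates the relevant bit. So $\psi$ is a polynomial of degree less than $p$ in one coordinate of $x$, or of degree less than $\mu$ in $a$.
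\item The list ends with $W$ copies of $y_{\mathrm{out}}-1$.
\end{itemize}
Thus $\varphi(z,\lambda,y)=0$ if and only if $y$ lists the gate values of $C^+(z,\lambda)$ and the output is $1$.

\paragraph{The oracle.}
Let $U$ be the space of polynomials $\sum_{j<M}f_j(a)t^j$ with $\deg f_j<\mu$ for $j<\mu$, and $\deg f_j\le2Mm$ for $j\ge\mu$. We call the terms with $j\ge\mu$ the \emph{top part}. The oracle $\pi$ specifies the coefficients of three lists:
\begin{itemize}
\item $R=(R_1,\dots,R_B)$, where each $R_b(z)$ is a top part;
\item $\Sigma$, a list of $\rho B/K$ tables of order $M$ with values in $U$;
\item $\Theta$, a list of $2\rho W/K$ tables of order $4M$ and width at most $8Mm$.
\end{itemize}
A coefficient is stored as a $\lceil\log p\rceil$-bit integer and read modulo $p$. So every oracle specifies lists of these types. Let $J_b=T_b+R_b$, a $U$-valued table of order $M$.

\paragraph{The circuit $\Phi$.}
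The circuit $\Phi^\pi$ will be a tautology exactly when the following conditions hold. We describe its layout in Section~\ref{sec:eff}.
\begin{enumerate}
\item[(G1)] All tables in $\Sigma$ and $\Theta$ are valid.
\item[(G2)] $\Theta(z)$ vanishes at $(a,t)=(\lambda,0)$, for all $z\in\Gamma$ and $0\le\lambda<\mu$.
\item[(G3)] $\Syn(R)$ is the top part of $\Sigma$.
\end{enumerate}

\paragraph{The algorithm $V$.}
For a flag $(z,\alpha)$, let $e(z,\alpha)\in\F[t]^{2W}$ be the result of substituting
\[x=z+tv(\alpha),\qquad a=\alpha,\qquad y_{(b,j)}=\frac1{j!}\frac{d^j}{dt^j}J_b\ip{z,\alpha}\]
into $\varphi$. The \emph{test} at $(z,\alpha)$ consists of (T1) and (T2) from Lemma~\ref{lem:decode}, together with:
\begin{enumerate}
\item[(T3)] $\Syn(e(\cdot,\alpha))(z)=\Theta\ip{z,\alpha}$;
\item[(T4)] $C^+(z,\lambda)=1$ for all $0\le\lambda<\mu$.
\end{enumerate}
The test reads the tables on at most $K+1$ lines and takes time $\poly(S,|C|)$.

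In one round, $V$ draws an integer of $\lceil\log p^{m+1}\rceil$ random bits. If this integer is the index of a flag, $V$ runs the test there. It performs $\lceil2/\eps\rceil$ rounds and accepts if no test fails. So if more than an $\eps$ fraction of the flags fail, $V$ accepts with probability at most $1/2$.

\subsection{Completeness}

Let $C$ be a tautology. Define $A_b=\Ext_\mu(T_b)$ and $Y_{(b,j)}=\partial^jA_b/j!$. The honest oracle stores the top part $R_b$ of $\Jet_M(A_b)$, together with
\[\Sigma=\Jet_M(\Syn(A)),\qquad\Theta=\Jet_{4M}\bigl(\Syn(\varphi(x,a,Y))\bigr).\]
It is zero on unused addresses.

By Lemma~\ref{lem:ext}, we have $J_b=\Jet_M(A_b)$, $\ \deg_xA_b<(M-2m)p$, and $\deg_aA_b\le Mm$. The polynomials $\varphi(x,a,Y)$ have degree less than $2Mp$ in $x$ and at most $4Mm$ in $a$. So all tables have the required types and are valid, and their interpolants are the traces of the polynomials that define them. This gives (G1), (G3), and (T1)--(T3).

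Finally, $Y(z,\lambda)$ lists the gate values of $C^+(z,\lambda)$, whose output is $1$. This gives (G2) and (T4).

\subsection{The Dichotomy}

Suppose that (G1)--(G3) hold and that at most an $\eps$ fraction of the flags fail the test. We show that $C$ is a tautology and that no flag fails.

Let $J^*$ be given by Lemma~\ref{lem:decode}. Put $A^*_b=\Ext_M(J^*_b)$ and $Y^*_{(b,j)}=\partial^jA_b^*/j!$. By Lemma~\ref{lem:ext}, the traces of $A_b^*$ are the interpolants of $J_b^*$. Also, $Y^*_{(b,j)}(z,a)$ is the coefficient of $t^j$ in $J_b^*(z)$. Consider the list
\[D=\Syn(\varphi(x,a,Y^*))-\Ext_{4M}(\Theta).\]
Each $Y^*_{(b,j)}$ has weight at most $6Mm$, so each entry of $D$ has weight at most $20Mm\le p/2$.

Suppose a flag passes (T3), and $J^*$ agrees with $J$ on the lines that the test reads there. Since $\Theta$ is valid, $D$ has zero trace at this flag. Such flags form at least a $1-\eps-(K+1)p\delta>1/2$ fraction. By Lemma~\ref{lem:sz}, \emph{all} traces of $D$ are zero.

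Fix $0\le\lambda<\mu$ and evaluate the trace of $D$ at the flag $(z,\lambda)$ at $t=0$. By (G2), the list of functions
\[z\longmapsto\varphi(z,\lambda,Y^*(z,\lambda))\]
has zero syndrome. It vanishes wherever $J^*(z)=J(z)$ and (T4) holds. These conditions exclude at most a $\delta+\eps\le1/K$ fraction of the points, so Lemma~\ref{lem:syn} shows that the list vanishes everywhere. Hence $Y^*(z,\lambda)$ lists the true gate values for all $z$ and $\lambda$, and $C$ is a tautology.

For $j<\mu$, the coefficients of $t^j$ in $J_b^*(z)$ and in $T_b(z)$ have degree less than $\mu$ and agree at $\mu$ values of $a$. So they are equal. By (G3), the top part of $J^*$ has the same syndrome as $R$, and the two agree outside a $\delta$ fraction of the points. By Lemma~\ref{lem:syn} they are equal too. Thus $J=J^*$.

Now (T1) and (T2) hold at every flag, because $J^*$ is valid and $\Syn(J^*)=\Sigma$. Condition (T3) holds at every flag because all traces of $D$ are zero, and (T4) holds because $C$ is a tautology.

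\subsection{Efficiency}\label{sec:eff}

\paragraph{The size of $\Phi$.}
An address names a table, a point, a coefficient and a bit. It has length $O(\log\vol(C))=O(S)$.

An input of $\Phi$ consists of two binary numbers, the index of a point $z$ and the index of one of the $B/K$ groups of $R$. The circuit accepts if either is out of range. Hence $2^{\ell(\Phi)}\le4p^mB/K$. Assign to each group its $\rho$ tables of $\Sigma$ and an equal share, $2\mu\rho$, of the tables of $\Theta$.

For each assigned table, $\Phi$ checks (G1) at the $p$ flags $(z,\alpha)$ and, for tables of $\Theta$, checks (G2) at $z$. This takes $p^{c_0}$ gates per table for an absolute constant $c_0$, which is how we choose $c_0$. The total is $O(\mu\rho p^{c_0})=O(\mu mK)$.

The circuit also checks (G3) at $z$ for this group. A top part has $3m(2Mm+1)\le\mu S^{O(1)}$ coefficients. For each coefficient, $\Phi$ reads $O(K)$ field elements and applies $\sigma$ twice, using $KS^{O(1)}$ gates. Altogether $|\Phi|\le\mu KS^{O(1)}$, and \eqref{eq:W} gives
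\[\vol(\Phi)\le p^mW\,S^{O(1)}\le\vol(C)\,S^{O(1)}/\mu.\]
Choose $c_1$ so that this is at most $\vol(C)/(2S)$. Every used address is read by $\Phi$ on some input, so there are at most $\vol(\Phi)$ of them.

\paragraph{Computing the honest oracle.}
Every stored value can be computed in time $\poly(S,|C|)$ from polynomially many of the bivariate polynomials $A_b(z+tv(a),a)$. Here we use that $\partial$ acts on them as $d/dt$.

The map $\Ext_\mu$ is linear. So $A_b(z+tv(a),a)$ is a sum over $z'\in\Gamma$ of the contribution of the single value $T_b(z')$. The box polynomial indicating $z'$ is $\prod_i(1-(x_i-z_i')^{p-1})$. Substituting $x=z+tv(a)$ into it and applying \eqref{eq:ext}, we can expand the contribution of $z'$ in time $\poly(S,|C|)$.

Let $w$ specify $b$, $z$ and a monomial in $(a,t)$. Let $\gamma(C,S,w,y)\in\{0,\dots,p-1\}$ be the coefficient of this monomial in the contribution of the $y$-th point, or $0$ if $y\ge p^m$. Summing over $y$ and reducing modulo $p$ gives the required coefficient. Choosing $c$ large enough completes the proof of Theorem~\ref{thm:step}.\qed

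\section{The Circuit Lower Bound}

\subsection{Certificates}

\begin{definition}
A \emph{certificate} for a circuit $C_0$ is a list of steps $(S_1,P_1),\dots,(S_r,P_r)$, with $r\ge0$, of the following form. Each pair $(C_{i-1},S_i)$ is admissible, and $P_i$ is a circuit of size at most $S_i$ that takes an address as input. The circuit $C_i$ is $\Phi_{C_{i-1},S_i}$ with its oracle gates replaced by $P_i$. The numbers $S_i$ and $2^{\ell(C_r)}$ are included in unary.

The certificate is \emph{valid} if $C_r$ is a tautology and each $V_{C_{i-1},S_i}^{P_i}$ always accepts. It is \emph{$S$-bounded} if all $S_i\le S$ and $2^{\ell(C_r)}\le S^c$. The language $\Cert$ consists of all pairs of a circuit and a valid certificate for it.
\end{definition}

By Theorem~\ref{thm:step}, $|C_i|\le S_i^{c+1}$ and $\vol(C_i)\le\vol(C_{i-1})/2$. In particular, $r\le\log\vol(C_0)\le2|C_0|$. So an $S$-bounded certificate has length $\poly(S,|C_0|)$.

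\begin{lemma}\label{lem:cert}
$\Cert\in\coRP$. If a certificate is valid, then all of $C_0,\dots,C_r$ are tautologies.
\end{lemma}

\begin{proof}
Check the syntax, construct the circuits $C_i$, test $C_r$ by brute force, and run each of the $r$ verifiers once. This takes polynomial time and always accepts valid certificates.

If $C_i$ is a tautology and the $i$-th verifier always accepts, the dichotomy shows that $C_{i-1}$ is a tautology. Downward induction proves the second statement. Now take an invalid certificate in which $C_r$ is a tautology, and let $i$ be the last step whose verifier does not always accept. The same induction shows that $C_i$ is a tautology. By the dichotomy, the $i$-th verifier accepts with probability at most $1/2$.
\end{proof}

A \emph{$\Cert$-relation} is a relation of the form ``$|w|\le q(|x|)$ and $f(x,w)\in\Cert$'', where $q$ is a polynomial and $f$ is computable in polynomial time. We call $w$ a \emph{witness} for $x$. The class $\calN$ consists of the languages $\{x:x\text{ has a witness}\}$ defined by such relations.

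We may add any polynomial-time condition to a $\Cert$-relation, by mapping the pairs that violate it to a fixed string outside $\Cert$. Hence $\cl{P}\subseteq\calN\subseteq\exists\cdot\coRP$, and $\calN$ is closed under polynomial-time many-one reductions.

From here through Section~\ref{sec:together}, we assume for a contradiction that
\begin{equation}\label{eq:assume}
\calN\subseteq\SIZE[O(n^k)]\qquad\text{for some integer }k\ge1.
\end{equation}

\subsection{Easy Witnesses}

The next lemma follows the approach of~\cite{MW20}. Its exponent does not depend on the relation.

\begin{lemma}\label{lem:easy}
There is an integer $e_1\ge1$, depending only on $k$, such that the following holds for every $\Cert$-relation. Every sufficiently long $x$ that has a witness has one of circuit complexity at most $|x|^{e_1}$.
\end{lemma}

\begin{proof}
Let $L_{\rm hard}$ be the $\cl{PSPACE}$ language of Theorem~\ref{thm:kannan}. It reduces to $L^\star$ by a polynomial-time map $\chi$ that sends strings of length $n\ge2$ to strings of length at most $n^d$, for an integer $d=d(k)\ge1$.

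Fix the relation. Let $L'$ consist of the triples $(x,s,y)$, with $s\le|x|^{e_1}$ written in binary, for which there exist a witness $w$ for $x$ and a circuit $D$ of size at most $s$ such that the following holds. When the algorithm of Theorem~\ref{thm:umans} uses $w$ to estimate the probability that the checker accepts $y$ with oracle $D$, its output is at least $2/3$. We have $L'\in\calN$.

Suppose that $x$ has a large length $n$, and that it has witnesses, all of complexity greater than $n^{e_1}$. We claim that $L^\star$ has circuits of size $n^{dk+1}$ on every length $j\le n^d$.

We use induction on $j$. If the claim holds below $j$, downward self-reducibility gives a circuit for length $j$ of size at most $s=n^{d'}$, where $d'$ depends only on $k$. With any oracle circuit of size at most $s$, the checker on $y\in\{0,1\}^j$ is a circuit of size at most $n^{d''}$ in its random bits, where $d''\ge d'$ depends only on $k$. Set $e_1=\lceil gd''\rceil$. Then every witness for $x$ yields accurate estimates. Hence
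\begin{equation}\label{eq:Lprime}
(x,s,y)\in L'\iff y\in L^\star\qquad\text{for all }y\in\{0,1\}^j.
\end{equation}
These triples have length $O(n^d)$. Fixing $x$ and $s$ in the circuit for $L'$ given by \eqref{eq:assume} yields a circuit of size $O(n^{dk})\le n^{dk+1}$. This proves the claim, and also proves \eqref{eq:Lprime} for all $j\le n^d$.

Finally, the language $\{(x,s,y'):(x,s,\chi(y'))\in L'\}$ is in $\calN$. Fixing $x$ and $s$ in its circuit gives a circuit of size $O(n^k)$ for $L_{\rm hard}$ on length $n$. This is impossible for large $n$.
\end{proof}

\subsection{From Exponential Sums to Short Certificates}

An instance of $\Sum$ consists of an index $i$ and a circuit $D$ whose output bits represent a nonnegative integer. The question is whether the $i$-th bit of $\sum_yD(y)$ is $1$. Instances may be padded. For a constant $n_0$ to be chosen below, consider the following statement.
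\begin{quote}
$\mathrm H(\ell)$: For every $n\ge n_0$, there is a circuit of size at most $n^{k+1}$ that solves all instances of $\Sum$ of length $n$ with $\ell(D)\le\ell$.
\end{quote}

\begin{lemma}\label{lem:nest}
There is an integer $e_2\ge1$, depending only on $k$, such that $\mathrm H(\ell)$ implies the following. If $D(w,y)$ is a circuit of size at most $n$, where $n\ge n_0$ and $|y|\le4\ell$, then $w\mapsto\sum_yD(w,y)$ has a circuit of size at most $n^{e_2}$.
\end{lemma}

\begin{proof}
First suppose that $|y|\le\ell$. A circuit of size $n^{O(1)}$ maps $w$ to a padded description of $D(w,\cdot)$, and the sum has $O(n)$ bits. So $\mathrm H(\ell)$ gives a circuit of size $n^{O(k)}$. In general, split $y$ into four blocks and sum over one block at a time.
\end{proof}

\begin{lemma}\label{lem:short}
There is an integer $e_3$, depending only on $k$, such that the following holds when $n_0$ is large enough, independently of $\ell$. Assume $\mathrm H(\ell)$. Then for every $n\ge n_0$, every tautology $C$ with $|C|\le n$ and $\vol(C)\le2^{4\ell}$ has a valid $n^{e_3}$-bounded certificate.
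\end{lemma}

\begin{proof}
Set
\[d_1=2e_1+1,\qquad d_2=(d_1k+3)e_2,\qquad e_3=(d_2+1)k+2.\]
For each $n$, let $S=n^{e_3}$, $\ n'=S^{c+1}$, and $S'=(n')^{e_3}$.

Define a $\Cert$-relation as follows. An instance is a triple $x=(C,1^n,j)$ with $|C|\le n$ and $j\le2n$, so that $n\le|x|\le n^2$ for large $n$. A witness is a valid $S'$-bounded certificate for $C$ with at least $j$ steps and with $S_1=\dots=S_j=S$. We take $n_0$ large enough for Lemma~\ref{lem:easy} to apply to this relation.

We prove the lemma by induction on $\vol(C)$, for all $n\ge n_0$ simultaneously. A \emph{$j$-prefix} is a sequence of steps $(S,P_1),\dots,(S,P_j)$ starting from $C$, in which every verifier always accepts and $C_j$ is a tautology. A \emph{name} for it is a string $\nu$ of length $n^{d_1}$ that contains $(C,1^n,j)$. If $j>0$, the name also contains a circuit whose truth table encodes a witness beginning with this prefix. From a name one can compute $S$ and $C_j$ in time $\poly(n)$.

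The empty prefix has a name. Suppose we have a $j$-prefix with a name $\nu$. If $2^{\ell(C_j)}\le S^c$, the prefix is the desired certificate. Otherwise $(C_j,S)$ is admissible, since $\log\vol(C_j)\le2n\le S$. We construct a named $(j+1)$-prefix in two steps.

\paragraph{Step 1: A small circuit for the next oracle.}
The map $(\nu,w,y)\mapsto\gamma(C_j,S,w,y)$ is computable in polynomial time. It has $O(n^{d_1})$ input bits and $O(n)$ output bits. Apply \eqref{eq:assume} to the language in $\cl{P}$ that gives its output bits, and fix $\nu$. This gives a circuit of size at most $n^{d_1k+3}$ for $\gamma(C_j,S,\cdot,\cdot)$. Since $\ell(C_j)\le4\ell$, Lemma~\ref{lem:nest} gives a circuit $E$ of size at most $n^{d_2}$ for the sum in Theorem~\ref{thm:step}(4).

Next, the value of $\pi_{C_j,S}$ at an address is computable in polynomial time from $\nu$, a description of $E$, and the address. These have total length at most $n^{d_2+1}$. Applying \eqref{eq:assume} again and fixing $\nu$ and $E$, we obtain a circuit $P_{j+1}$ for $\pi_{C_j,S}$ of size at most $n^{(d_2+1)k+2}=S$.

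The two languages in $\cl{P}$ used here are fixed once $e_3$ is fixed. Their running times affect the choice of $n_0$, but they do not affect the exponent $k$ in \eqref{eq:assume}. So the definition of $e_3$ is not circular.

\paragraph{Step 2: A new name.}
By completeness, appending $(S,P_{j+1})$ gives a $(j+1)$-prefix. The tautology $C_{j+1}$ has size at most $n'$ and smaller volume than $C$. By the induction hypothesis, it has a valid $S'$-bounded certificate. Appending that certificate gives a witness for $(C,1^n,j+1)$.

By Lemma~\ref{lem:easy}, this instance has a witness of circuit complexity at most $n^{2e_1}$, possibly a different one. By Lemma~\ref{lem:cert}, the first $j+1$ steps of that witness form a $(j+1)$-prefix. This prefix has a name.

\medskip
A prefix has at most $\log\vol(C)$ steps, so the process ends with a valid $S$-bounded certificate.
\end{proof}

\subsection{Putting Everything Together}\label{sec:together}

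\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume \eqref{eq:assume}. For a circuit $D$ and a candidate circuit $G$ for its prefix sums, let $C_{D,G}$ be the circuit that on input $0\le y<2^{\ell(D)}$ checks
\[G(0)=0\qquad\text{and}\qquad G(y+1)=G(y)+D(y).\]
If $C_{D,G}$ is a tautology, then $G(2^{\ell(D)})=\sum_yD(y)$.

Let $L$ be the set of instances $(D,i)$, of any length $n$, for which there exist
\begin{itemize}
\item a circuit $G$ of size at most $n^{2e_2}$ such that the $i$-th bit of $G(2^{\ell(D)})$ is $1$, and
\item a valid $n^{(2e_2+1)e_3}$-bounded certificate for $C_{D,G}$.
\end{itemize}
Then $L\in\calN$, and $L\subseteq\Sum$ by Lemma~\ref{lem:cert}. The definition of $L$ involves neither $\ell$ nor $n_0$.

Choose $n_0$ large enough for Lemma~\ref{lem:short}, and so that $L$ has circuits of size $n^{k+1}$ for all $n\ge n_0$. The restriction of $\Sum$ to $\ell(D)=1$ is in $\cl{P}$, so we may also assume that $\mathrm H(1)$ holds.

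We show that $\mathrm H(\ell)$ implies $\mathrm H(\ell+1)$. Let $(D,i)\in\Sum$ have length $n\ge n_0$, with $\ell(D)\le\ell+1$. Apply Lemma~\ref{lem:nest} to the function $(w,y)\mapsto D(y)\cdot[y<w]$, which has a circuit of size at most $n^2$. We get a circuit $G$ of size at most $n^{2e_2}$ for the prefix sums of $D$. So $C=C_{D,G}$ is a tautology of size at most $n^{2e_2+1}$.

If $2^{\ell(C)}\le|C|$, the certificate with no steps is valid and bounded as required. Otherwise $\vol(C)\le2^{2\ell+2}\le2^{4\ell}$, and Lemma~\ref{lem:short} supplies the certificate. In both cases $(D,i)\in L$. Thus $L$ agrees with $\Sum$ on all instances with $n\ge n_0$ and $\ell(D)\le\ell+1$, and the circuits for $L$ establish $\mathrm H(\ell+1)$.

Hence $\mathrm H(\ell)$ holds for every $\ell$. By Lemma~\ref{lem:short}, every tautology has a valid certificate of polynomial length. So $\Sigma_2\cl{P}\subseteq\calN$: guess the existential witness, together with a certificate for the remaining universal statement. With \eqref{eq:assume}, this contradicts Theorem~\ref{thm:kannan}.
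\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary~\ref{cor:superpoly}]
Let $\eta>0$ be a small constant. Consider the language of pairs $(N,x)$, of total length $n$, such that some computation of the nondeterministic machine $N$ on $x$ outputs a member of $\Cert$ within $T(n)^\eta$ steps. For small enough $\eta$, this language is in $\cl{MATIME}[T]$ by Lemma~\ref{lem:cert}.

On sufficiently long inputs, every language in $\calN$ is obtained from it by fixing $N$. If it had circuits of size $O(n^k)$, then so would every language in $\calN$. This contradicts Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:derand}]
If $\Cert\in\NP$, then $\calN\subseteq\NP$, and Theorem~\ref{thm:main} applies directly.

Under the second hypothesis, $\calN\subseteq\cl{NTIME}[2^n]$. Every language in $\cl{NTIME}[2^n]$ reduces to one bounded halting problem in $\cl{NEXP}$ by prepending a fixed string. So $\cl{NEXP}\subseteq\Ppoly$ would give $\calN\subseteq\SIZE[O(n^k)]$ for a single $k$, contradicting Theorem~\ref{thm:main}.
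\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unsat}]
After negating the output, we must verify that $C$ is a tautology. If $|C|\ge2^\ell$, or $\ell$ is below a suitable constant, use brute force. Otherwise $S=\lceil2^{\ell/(2c)}\rceil$ is admissible.

Merlin sends a sorted list of at most $\vol(\Phi_{C,S})$ addresses, which defines an oracle $\pi$ equal to $1$ exactly on the list. Arthur evaluates $\Phi^\pi_{C,S}$ on all its inputs and then runs $V_{C,S}^\pi$. Theorem~\ref{thm:step} gives completeness and soundness. The running time is
\[\bigl(\vol(C)/S+(S|C|)^c\bigr)\poly(|C|)\le2^{(1-1/(2c))\ell}\poly(|C|).\qedhere\]
\end{proof}

\end{document}
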